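\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\begin{document}

\title{Resonance, smooth perturbations and pathological center foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $C^\infty$ volume preserving partially hyperbolic diffeomorphisms of closed manifolds. We introduce a linear condition along unstable disks, called resonance, and show that it holds for the map or its inverse whenever volume is not singular along a center foliation. We then show that resonance is nowhere dense. Consequently, for a $C^\infty$ open and dense set of diffeomorphisms, every center foliation is pathological. This proves the conjecture of Saghin and Xia in the smooth category, in all dimensions and with no further hypothesis on the dynamics.
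\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold of dimension $d$ with a smooth volume $m$. A diffeomorphism $f$ of $M$ is {\it partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into three nontrivial bundles and a Riemannian metric such that, at every point, unit vectors $v^s,v^c,v^u$ in these bundles satisfy
\begin{enumerate}
\item $\|Df(v^s)\|<1<\|Df(v^u)\|$;
\item $\|Df(v^s)\|<\|Df(v^c)\|<\|Df(v^u)\|$.
\end{enumerate}
We fix the dimensions of the bundles and write $p=\dim E^u$, $\ell=\dim E^c$, $q=d-p\geq2$ and $E^{cs}=E^c\oplus E^s$. Let $\PH$ be the space of such diffeomorphisms that are $C^\infty$ and preserve $m$, with the $C^\infty$ topology.

The bundles $E^s$ and $E^u$ are tangent to absolutely continuous foliations $W^s$ and $W^u$ (see \cite{BP}, \cite{AVW1}). A {\it center foliation} is an $f$-invariant continuous foliation $W^c$ with $C^1$ leaves tangent to $E^c$. It is {\it pathological} if some set of full volume meets every leaf in a set of zero leaf volume. A pathological foliation is not absolutely continuous in any of the usual senses. Saghin and Xia conjectured that the center foliation of a generic volume preserving partially hyperbolic diffeomorphism, when it exists, is not absolutely continuous \cite[Conjecture 1]{SX}. We prove the following.

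\begin{thm}\label{main}
There is an open and dense subset of $\PH$ on which every center foliation is pathological.
\end{thm}

The center may have any dimension, and its leaves need not be compact. We do not assume ergodicity, accessibility, center bunching, dynamical coherence or the existence of periodic points.

The first open sets with pathological center foliation are due to Shub and Wilkinson \cite{SW}; see also \cite{RW}. Their mechanism is a conflict between the center Lyapunov exponents and the growth of the center leaves. With $C^1$ perturbations, it was extended to time-one maps of Anosov flows in \cite{BB}, to compact center leaves in \cite{HP}, and to non-compact leaves on tori in \cite{SX} and \cite{CM}. Results that apply to smooth perturbations have concerned particular families. Gogolev \cite{Go} obtained a $C^1$ open and $C^r$ dense set among partially hyperbolic Anosov diffeomorphisms of the $3$-torus, using periodic data. Avila, Viana and Wilkinson showed that absolute continuity is a rigid property near geodesic flows of negatively curved surfaces \cite{AVW1}, and for classes of systems with compact center leaves \cite{AVW2}. Without an invariant volume, absolute continuity can be robust \cite{VY}. The survey \cite{HHU1} asks for a $C^1$ open and $C^\infty$ dense set on which absolute continuity fails. Theorem \ref{main} gives the density, with openness in the $C^\infty$ topology. We make no claim about $C^1$ openness or about maps of finite regularity.

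We do not use Lyapunov exponents. Take a smooth vector field along an unstable disk, and project it to the disk along $E^{cs}$. The result is in general only H\"older continuous. We call $f$ {\it resonant} if, for some disk and some field not everywhere tangent to it, the projection has smooth divergence. We show that if neither $f$ nor $f^{-1}$ is resonant, then sliding along center leaves distorts volume by a definite amount, however short the slide. This step is in the spirit of the invariance principle (see \cite{Le}, \cite{AV}, \cite{CP}), but it requires no control on the growth of the leaves.

To remove resonance we face the fact that $E^{cs}$ depends only in a H\"older way on the map, so that returns to the support of a smooth perturbation may cancel its direct effect. We test the divergence against functions that are locally constant at all points which return. Using orbits that avoid the support of a perturbation is a familiar idea; compare the Keepaway Lemma of \cite{HHU2}. We also use the idea of overcoming a finite dimensional family of H\"older obstructions with many random parameters, which comes from the theory of prevalence \cite{HSY} and was used for accessibility in \cite{LZ}.

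Section 2 defines resonance and shows that it is a closed condition. Section 3 compares volume on two nearby disks. Section 4 proves that the absence of resonance makes center foliations pathological. Section 5 contains the perturbation argument, the proof of Theorem \ref{main} and examples.

\section{Variations and resonance}

Our statements are local in $f$. We fix $f_0\in\PH$, a smooth adapted metric for which its three bundles are almost orthogonal, a thin cone field around $E^u_{f_0}$, and a small $C^1$ neighborhood $\cU\subset\PH$ of $f_0$. A {\it disk} is a smooth $p$-dimensional disk tangent to the cone field. It is {\it unstable} if it lies in an unstable leaf. There are constants $\kappa<1<\lambda$ and continuous functions $\mu>\lambda$ and $\nu\geq1$, with $\nu<\kappa\mu$, such that the following holds. If $f\in\cU$ and $P$ is a $p$-plane in the cone at $x$, then $Df(P)$ is in the cone and
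\begin{equation}\label{dom}
\|(Df|_P)^{-1}\|^{-1}>\mu(x),\qquad \|Df:T_xM/P\to T_{f(x)}M/Df(P)\|<\nu(x).
\end{equation}

At $x\in M$ we use exponential coordinates $(u,y)\in\R^p\times\R^q$, where $\R^p=E^u_{f_0}(x)$ and $\R^q$ is its orthogonal complement. Fix a small $r>0$, let $B=\{|u|\leq r\}$, and call $\{|u|\leq r,\ |y|\leq r\}$ the {\it cylinder} at $x$. Suppose that a disk passing close to $x$ is the graph of a function $\ph$ on $B$. Its image contains the graph of a function $\ph_+$ over a slightly larger ball in the chart at $f(x)$. In the coordinate $u$, the map $f^{-1}$ between these graphs is a map $\Theta:B\to B$ with $\|D\Theta\|\leq\lambda^{-1}$. We write $D_f(x)$ for the unstable disk through $x$ that is a graph over $B$, and $\|\cdot\|_k$ for the $C^k$ norm.

We use the standard properties of this graph transform (see \cite{HPS}). Under iteration all derivatives of $\ph$ stay bounded. If the disk carries a smooth measure $e^\beta du$, then so do all derivatives of $\beta$ of positive order. Each bound involves only the initial data and finitely many derivatives of $f$. The iterated graphs approach unstable disks, and $D_f(x)$ depends continuously on $(f,x)$, both in the $C^\infty$ sense. The invariant bundles are continuous in $f$ and H\"older in $x$, locally uniformly in $f$.

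Let $D$ be a disk with a smooth positive measure $v$. A {\it variation} on $D$ is a distribution
$$\xi(F)=\int_D\big(dF(Y)+bF\big)\,dv,$$
where $Y$ is a smooth section of $TM|_D$, $b$ is a smooth function, and $F$ is a smooth function on $M$ vanishing near $\partial D$. One should think of the derivative of a family of disks with measures. Two pairs $(Y,b)$ give the same variation exactly when they differ by $(Z,\dv_vZ)$ with $Z$ tangent to $D$. Let $\pi_f$ be the projection onto $TD$ along $E^{cs}_f$. For a smooth function $\psi$ with compact support in the interior of $D$, put
$$R_f(\xi,\psi)=\int_D\big(d\psi(\pi_fY)+b\psi\big)\,dv .$$
This depends only on $\xi$ and $\psi$, and $R_f(f_*\xi,\psi\circ f^{-1})=R_f(\xi,\psi)$.

\begin{dfn}
A variation $\xi$ is resonant if $R_f(\xi,\psi)=0$ for all $\psi$. The map $f$ is resonant if some unstable disk carries a nonzero resonant variation.
\end{dfn}

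This agrees with the definition in the introduction, since the condition says that $\dv_v(\pi_fY)=b$.

If $D$ is a graph in a chart, then $\xi$ has a unique representation with $dv=du$ and $Y=(0,w)$. In this representation
$$R_f(\xi,\psi)=\int\big(d\psi(\Pi w)+b\psi\big)\,du,$$
where $\Pi w$ is the $u$-component of $\pi_f(0,w)$. A resonant variation with $w\equiv0$ is zero. Put $\hat\xi=(w,Dw,b)$. To compute $\xi_+=f_*\xi$, we apply $Df$ to $(0,w)$, split the result into a tangent and a vertical vector, change variables, and integrate the tangent part by parts. This gives
\begin{equation}\label{rec}
\hat\xi_+=A\cdot(\hat\xi\circ\Theta),
\end{equation}
where $A$ is a matrix function with bounded derivatives of every order. Also $|w_+|\geq L_1^{-1}|w\circ\Theta|$, for a constant $L_1>1$ that is uniform on $\cU$.

\begin{lem}\label{smooth}
Let $L\geq1$. For every large $k$ there is $C_k$ such that a relation of the form \eqref{rec} implies
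$$\|\hat\xi_+\|_k\leq(2L)^{-1}\|\hat\xi\|_k+C_k\|\hat\xi\|_0 .$$
If consecutive terms of $\hat\xi_0,\dots,\hat\xi_n$ are so related, and $\|\hat\xi_i\|_0\leq L^{n-i}\ep$ for all $i$, then
$$\|\hat\xi_n\|_k\leq2LC_k\ep+(2L)^{-n}\|\hat\xi_0\|_k .$$
\end{lem}

\begin{proof}
We have $\|\hat\xi_+\|_k\leq\|A\|_0\lambda^{-k}\|\hat\xi\|_k+C\|\hat\xi\|_{k-1}$. Take $k$ with $\|A\|_0\lambda^{-k}<1/(4L)$, and interpolate the last norm between $\|\hat\xi\|_k$ and $\|\hat\xi\|_0$. The second statement follows by iteration.
\end{proof}

Fix $L=2L_1$. A {\it chain} at $x$ is a sequence of resonant variations $\xi_{-n}$ on $D_f(f^{-n}x)$, $n\geq0$, such that $f_*\xi_{-n-1}$ restricts to $\xi_{-n}$ and $\sup_nL^{-n}\|\hat\xi_{-n}\|_k<\infty$ for every $k$. Its {\it size} is $|\xi|=\sup_nL^{-n}\|\hat\xi_{-n}\|_0$. It is {\it normalized} if $|\xi|=\|\hat\xi_0\|_0=1$. Lemma \ref{smooth} gives
\begin{equation}\label{chain}
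\|\hat\xi_{-n}\|_k\leq C_k|\xi|L^n,
\end{equation}
with new constants $C_k$, each depending on finitely many derivatives of $f$. Hence, if $f_i\to f$, any sequence of chains of bounded size for the maps $f_i$ has a subsequence converging term by term in $C^\infty$ to a chain for $f$.

\begin{lem}\label{renorm}
Let $\xi$ be a resonant variation on an unstable disk, and let $z$ be an interior point where $w\neq0$. Then there is a normalized chain at some point of the $\omega$-limit set $\omega(z)$. In particular, the set of resonant maps is closed.
\end{lem}

\begin{proof}
For large $n$, the variation $f^n_*\xi$ restricts to a variation $\xi_n$ on $D_f(f^nz)$. The numbers $\ep_n=\|\hat\xi_n\|_0$ satisfy $\ep_n\geq cL_1^{-n}$, so $L^n\ep_n\to\infty$. Let $n\to\infty$ along the times at which $L^n\ep_n$ exceeds all its earlier values. Then $\ep_{n-i}\leq L^i\ep_n$. For fixed $i$ and large $k$, Lemma \ref{smooth} gives $\|\hat\xi_{n-i}\|_k/\ep_n\leq2LC_kL^i+o(1)$. A subsequence of $(\xi_{n-i}/\ep_n)_{i\geq0}$ therefore converges to a normalized chain.

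So $f$ is resonant if and only if it has a normalized chain, and this property passes to limits.
\end{proof}

The next lemma provides the point at which we will perturb.

\begin{lem}\label{nonrec}
If $f$ is resonant, there is a chain at a point $x$ such that $w_0\neq0$ at $x$ and $\inf_{n\geq1}d(f^{-n}x,x)>0$.
\end{lem}

\begin{proof}
We first note that, for any $y\in M$, every unstable disk contains a point $z$ with $y\notin\omega(z)$. Choose $T$ with $\lambda^T>40T$, and a ball around $y$ whose first $T$ preimages have diameter less than $r/(100T)$. An unstable disk of radius $r$ contains a disk of radius $r/(20T)$ missing these $T$ sets, and the $T$-th image of the smaller disk contains a disk of radius $r$. Repeating this construction produces $z$.

Let $G$ be the set of points carrying a normalized chain. It is compact and nonempty. By Zorn's lemma, there is a minimal set $X$ among the compact invariant sets that meet $G$. Take a normalized chain at some $y\in X\cap G$, and let $U$ be the set of interior points of $D_f(y)$ where $w_0\neq0$. If $U\subset X$, choose $z\in U$ with $y\notin\omega(z)$. Then $\omega(z)$ is a proper compact invariant subset of $X$, and it meets $G$ by Lemma \ref{renorm}. This is a contradiction.

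So there is $x\in U\setminus X$. Its backward orbit approaches $X$, hence stays away from $x$. For a fixed large $n_0$ and all $n\geq 0$ we have $D_f(f^{-n}x)\subset f^{n_0}D_f(f^{-n-n_0}y)$. The restrictions of the variations $f^{n_0}_*\xi_{-n-n_0}$ form the required chain.
\end{proof}

\section{Nearby disks}

In this section $f=f_0$ has a center foliation $W^c$, with leaf distance $d^c$. The local stable manifolds through a center plaque form a $C^1$ manifold $W^{cs}_{loc}$ of uniform size, tangent to $E^{cs}$ \cite[Theorem 6.1]{HPS}. These manifolds need not form a foliation.

Fix a small $\delta_0>0$. A pair $(y,y')$ is {\it linked} if there are $z,z'$ with $y\in W^s_{\delta_0}(z)$, $y'\in W^s_{\delta_0}(z')$ and $d^c(z,z')\leq4\delta_0$. Linked pairs have two properties.
\begin{enumerate}
\item[(L1)] If $d(fy,fy')\leq\delta_0$, then $(fy,fy')$ is linked through $fz,fz'$. Indeed $d(fz,fz')\leq3\delta_0$, and leaves are almost straight at small scales.
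\item[(L2)] The angle between $y'-y$ and $E^{cs}(y)$ tends to zero uniformly with $d(y,y')$. Indeed both points lie in $W^{cs}_{loc}(z)$.
\end{enumerate}
The pair is {\it asymptotic} if $d(f^ny,f^ny')$ is at most $\delta_0$ for all $n\geq0$ and tends to zero. By (L1), this implies $d^c(f^nz,f^nz')\to0$.

Fix a point $x_0$ and exponential coordinates $(u,t,s)\in\R^p\times\R^\ell\times\R^{q-\ell}$ at $x_0$ whose axes are $E^u,E^c,E^s$. For $t$ near $0$, let $D_t=\{(u,t,0):|u|\leq2r\}$, with the measure $du$. The following proposition says that two such disks cannot be almost entirely matched along the center.

\begin{prop}\label{gap}
Suppose that $f$ is not resonant. There is $\eta>0$ with the following property. Let $U\subset\R^p$ be a small ball near $0$, and let $t\neq t'$ be sufficiently close, depending on $U$. Let $\Lambda$ be a measure on the pairs in $D_t\times D_{t'}$ whose $u$-coordinates both lie in $U$. Assume that both marginals of $\Lambda$ are at most $du$, and that almost every pair is linked and not asymptotic. Then the mass of $\Lambda$ is at most $(1-\eta)|U|$.
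\end{prop}

\begin{proof}
Write $D,D'$ for the two disks and $v,v'$ for their measures. Suppose that the mass exceeds $(1-\eta)|U|$, where $\eta<2^{-p-1}$. We will construct a function $F$ with mean zero on each disk for which $F(y)-F(y')$ has a definite positive $\Lambda$-average. We use a small threshold $\delta$ and a large time $n_1$. The order of choices is $\delta$, $\eta$, $U$, $n_1$, $|t-t'|$. The constants $c,C>0$ are independent of all these, and $o(\cdot)$ refers to $\delta\to0$.

\smallskip
{\it Step 1. Differences and cells.} Let $z\in D$ lie over $U$. In the charts at the points $f^jz$, the iterates of $D$ and $D'$ give graphs $\ph_j,\ph_j'$ over $B$, as long as they stay close. Their measures are proportional to $e^{\beta_j}du$ and $e^{\beta_j'}du$, where $\beta_j(0)=\beta_j'(0)=0$. Put $\Delta\ph_j=\ph'_j-\ph_j$, $\Delta\beta_j=\beta_j'-\beta_j$, and
$$\zeta_j=(\Delta\ph_j,D\Delta\ph_j,D^2\Delta\ph_j,D\Delta\beta_j),\qquad \ep_j(z)=\|\zeta_j\|_0 .$$
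Initially $\|\zeta_0\|_k\leq C_k|t-t'|\leq C_k'\ep_0(z)$.

The $\zeta_j$ satisfy a recursion of the form \eqref{rec}. To see this, write $f=(f_1,f_2)$ in the charts. The function $H=f_2-\ph'_{j+1}\circ f_1$ vanishes on the graph of $\ph_j'$, so
$$\Delta\ph_{j+1}\big(f_1(u,\ph_j(u))\big)=H(u,\ph'_j(u))-H(u,\ph_j(u)).$$
This is a smooth matrix function times $\Delta\ph_j(u)$. Apply the same reasoning to
$$\beta_{j+1}\big(f_1(u,\ph_j(u))\big)=\beta_j(u)-\log\big|\det D_u[f_1(u,\ph_j(u))]\big|+\text{const}.$$
It shows that, up to a constant, $\Delta\beta_{j+1}$ is linear in $(\Delta\beta_j,\Delta\ph_j,D\Delta\ph_j)\circ\Theta$, with coefficient $1$ on the first entry. Differentiating gives the recursion. In particular $\ep_{j+1}\leq C\ep_j$.

Let $\tau(z)\leq\infty$ be the first $j$ with $\sum_{i\leq j}\ep_i(z)^2>\delta^2$. The graphs are defined up to this time. For $j<\tau(z)$, the {\it cell} $Q(j,z)$ is the set of points of $D\cup D'$ whose iterates of order $0,\dots,j$ lie in the cylinders at $z,\dots,f^jz$. Its image under $f^j$ is the union of the graphs of $\ph_j$ and $\ph'_j$.

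There is a fixed $n_0$ such that, if $n_0\leq i\leq j$ and $Q(i,z')$ meets $Q(j,z)$, then
\begin{equation}\label{compare}
Q(i,z')\subset Q(i-n_0,z),\qquad \ep_i(z')\leq C\ep_{i-n_0}(z).
\end{equation}
Indeed, up to time $i-n_0$ the iterates of both cells have diameter at most $C(\lambda^{-n_0}r+\delta)$, which gives the inclusion. The graphs of $(i,z')$ then arise from those of $(i-n_0,z)$ by applying $f^{n_0}$, and the computation above gives the inequality. By bounded distortion, we also have $v(Q(j-n_0,z))\leq Cv(Q(j,z))$.

\smallskip
{\it Step 2. Linked pairs.} Fix $r'<r$; its value is chosen in Step 3, independently of $\delta$. Let $(y,y')\in D\times D'$ be a linked pair over $U$. By (L2), $d(y,y')\leq C|t-t'|$. Suppose that one of the two points is in $Q(j,z)$ and that its $j$-th iterate has $|u|\leq r'$. We claim that both points are in $Q(j,z)$, that they are linked at all times $i\leq j$, and that the coordinates $u,u'$ of $f^iy,f^iy'$ satisfy
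\begin{equation}\label{slide}
u'-u=-\Pi\,\Delta\ph_i(u)+o(\ep_i(z)).
\end{equation}

For two nearby linked points on the graphs of $\ph_i$ and $\ph_i'$, formula \eqref{slide} follows by projecting their difference along $E^{cs}$ and using (L2). It shows that their distance is at most $C\ep_i(z)\leq C\delta$. Their images are then linked, by (L1). One image lies in the next cylinder with a margin independent of $\delta$, so the other lies there too. The claim follows by induction.

Taking $z=y$, we see that the pair is asymptotic if $\tau(y)=\infty$. So $\tau$ is finite almost everywhere for the first marginal of $\Lambda$. Hence it is finite on at least half of the concentric ball $\frac12U\subset D$.

\smallskip
{\it Step 3. Good times.} Call $j$ {\it good} for $z$ if $n_1\leq j<\tau(z)$ and
\begin{equation}\label{good}
\ep_i(z)\leq\lambda^{(j-i)/2}\ep_j(z)\qquad\text{for all }i\leq j.
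\end{equation}
If $\tau(z)<\infty$, then
\begin{equation}\label{enough}
\sum_{j\text{ good}}\ep_j(z)^2\geq c\delta^2 .
\end{equation}
Indeed, $\sum_{j<\tau}\ep_j^2\geq\delta^2/C$. To each $j<\tau$ assign an $i\leq j$ maximizing $\lambda^{i/2}\ep_i$. The time $i$ satisfies \eqref{good}, and $\ep_j^2\leq\lambda^{-(j-i)}\ep_i^2$. So the times satisfying \eqref{good} carry a definite proportion of the sum. Those below $n_1$ contribute an amount that tends to zero with $|t-t'|$.

At a good time, Lemma \ref{smooth}, used with $\lambda^{1/2}$ in place of $L$, gives $\|\zeta_j\|_k\leq C_k\ep_j$ for all $k$. Thus the data consisting of the chart, $\ph_j$, $\beta_j$, $\Delta\ph_j/\ep_j$ and $\Delta\beta_j/\ep_j$ lie in a fixed $C^\infty$ compact set. As $n_1\to\infty$ they approach the compact subset where the graph is an unstable disk. To each datum associate the variation $\xi$ with
$$(w,b)=e^{\beta}(\Delta\ph,\Delta\beta)/\ep .$$
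Fix a bump function $\chi\geq0$ supported in the interior of $B$. For a test function $\psi$, put
$$\psi^\beta=\psi-\chi\,\frac{\int\psi e^\beta du}{\int\chi e^\beta du}.$$

Suppose that the graph is unstable and that $R_f(\xi,\psi^\beta)=0$ for all $\psi$. Then $(w,b-ae^\beta)$ is resonant for some constant $a$, so it vanishes. Hence $\Delta\ph=0$ and $\Delta\beta$ is constant, contrary to $\|\zeta/\ep\|_0=1$. By compactness, there are $c_0>0$ and a finite family of test functions such that, if $n_1$ is large, every good pair $(j,z)$ has a function $\psi$ in the family with
\begin{equation}\label{nondeg}
R_f(\xi,\psi^{\beta_j})\geq c_0 .
\end{equation}
Choose $r'<r$ so that $\chi$ and this family are supported in $\{|u|\leq r'\}$.

\smallskip
{\it Step 4. The function $F$.} Take $n_1\geq n_0$ so large that all cells $Q(j,z)$ with $z\in\frac12U$ and $j\geq n_1$ lie over $U$. For each $j$, consider the points $z\in\frac12U$ for which $j$ is good. Choose one with $\ep_j(z)$ at least half the supremum, discard all those whose cells meet $Q(j,z)$, and repeat. This gives finitely many disjoint cells of level $j$. For a chosen cell $Q=Q(j,z)$, write $\ep_Q=\ep_j(z)$. By \eqref{compare} and \eqref{enough},
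\begin{equation}\label{lower}
\sum_Q\ep_Q^2\,v(Q)\geq c\int_{\frac12U}\sum_{j\text{ good}}\ep_j(z)^2\,dv(z)\geq c'\delta^2|U| .
\end{equation}
We keep only finitely many levels, enough to retain this bound with $c'/2$. For any $y\in D\cup D'$, apply \eqref{compare} to the chosen cell of highest level containing $y$. This gives
\begin{equation}\label{upper}
\sum_{Q\ni y}\ep_Q^2\leq C\delta^2 .
\end{equation}

For a chosen cell $Q=Q(j,z)$, take $\psi$ as in \eqref{nondeg}. Let $\Psi_Q$ equal $\psi^{\beta_j}$ on $Q\cap D$ and $\psi^{\beta_j'}$ on $Q\cap D'$, evaluated at the $u$-coordinate of the $j$-th iterate, and zero elsewhere. It has mean zero for both $v$ and $v'$. Put $F=\sum_Q\ep_Q\Psi_Q$, and let $F_i$ be the part of this sum of level $i$.

If $i<j$, then $f^i(Q\cap D)$ has diameter at most $C\lambda^{-(j-i)}$. By \eqref{compare} and \eqref{good}, the oscillation of $F_i$ on $Q\cap D$ is at most
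$$C\lambda^{-(j-i)}\ep_{i-n_0}(z)\leq C\lambda^{-(j-i)/2}\ep_Q.$$
Since $\Psi_Q$ has mean zero, $|\int F_i\,\ep_Q\Psi_Q\,dv|\leq C\lambda^{-(j-i)/2}\ep_Q^2v(Q)$. Summing gives $\int F^2dv\leq C\sum_Q\ep_Q^2v(Q)$. The same argument applies on $D'$. By \eqref{upper},
\begin{equation}\label{ltwo}
\int F^2dv+\int F^2dv'\leq C\delta^2|U| .
\end{equation}

\smallskip
{\it Step 5. Conclusion.} Let $(y,y')$ be a linked pair over $U$. If neither point is in the part of $Q$ where $|u|\leq r'$, then $\Psi_Q$ vanishes at both. Otherwise Step 2 applies. Dropping the index $j$, we obtain
$$\Psi_Q(y)-\Psi_Q(y')=\ep_Q\big(g_Q(y)+o(1)\big),$$
where
$$\ep_Q\,g_Q=d\psi^\beta(\Pi\Delta\ph)+\chi\,\frac{\int\psi^\beta\Delta\beta\,e^\beta du}{\int\chi e^\beta du}.$$
The function $g_Q$ is bounded and supported in $Q\cap D$, and $\int g_Qe^\beta du=R_f(\xi,\psi^\beta)\geq c_0$. Thus $\int g_Q\,dv\geq cv(Q)$. Put $G=\sum_Q\ep_Q^2g_Q$. By \eqref{lower} and \eqref{upper},
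$$F(y)-F(y')=G(y)+o(\delta^2),\qquad |G|\leq C\delta^2,\qquad\int G\,dv\geq c\delta^2|U| .$$

Each marginal of $\Lambda$ is obtained from $du$ on $U$ by removing mass at most $\eta|U|$. Therefore
$$\int\big(F(y)-F(y')\big)\,d\Lambda\geq(c-C\eta-o(1))\,\delta^2|U| .$$
On the other hand, $F$ has mean zero on both disks. By \eqref{ltwo} and the Cauchy--Schwarz inequality, the same integral is at most $C\delta\sqrt\eta\,|U|$. Fix $\delta$ so that the term $o(1)$ is less than $c/2$, and then take $\eta$ small. The two estimates contradict each other.
\end{proof}

\section{Absolute continuity}

Let $W^c$ be a center foliation of $f\in\PH$. The conditional measures of $m$ in foliation boxes fit together into locally finite measures $m_x$ on the leaves, defined up to scaling for almost every $x$ \cite[Section 3.2]{AVW1}. We normalize them by $m_x(B^c(x,1))=1$, where $B^c$ denotes a ball in the leaf. Then $f^n_*m_x=J_n(x)\,m_{f^nx}$ for a positive multiplicative cocycle $J_n$. Put
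$$A=\{x:\ \liminf_{\rho\to0}\rho^{-\ell}m_x(B^c(x,\rho))<\infty\}.$$
This set is invariant. By the differentiation theorem for measures, the restriction of $m_x$ to $A$ is absolutely continuous with respect to leaf volume. Also, any finite measure on a plaque has infinite density only on a set of zero leaf volume. Covering $M$ by finitely many foliation boxes, we see that $W^c$ is pathological if $m(A)=0$.

Let $A^\pm$ be the set of $x\in A$ such that
$$m_x\{y:\ d^c(f^nx,f^ny)\to0\text{ as }n\to\pm\infty\}>0 .$$

\begin{lem}\label{twosided}
$m(A^+\cap A^-)=0$.
\end{lem}

\begin{proof}
Suppose not. By Egorov's theorem, there is a set $K\subset A^+\cap A^-$ of positive measure on which $m_x(B^c(x,\rho))\to0$ uniformly as $\rho\to0$. For $x\in K$, there is a set $S$ with $m_x(S)>0$ and $f^nS\subset B^c(f^nx,\rho_n)$, where $\rho_n\to0$ as $n\to+\infty$. Then
$$m_x(S)\leq J_n(x)\,m_{f^nx}(B^c(f^nx,\rho_n)).$$
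So $J_n(x)\to\infty$ along the positive return times to $K$. The same holds along the negative ones.

Thus $n\mapsto J_n(x)$, restricted to the return times, attains its minimum at finitely many times. Consider the points of $K$ for which $0$ is the first of these times. By the cocycle identity, they form a measurable set that almost every orbit through $K$ visits exactly once. This contradicts Poincar\'e recurrence.
\end{proof}

The next lemma is the classical absolute continuity argument, carried out inside $W^{cs}_{loc}$. We include it because $f$ is not assumed to be dynamically coherent.

\begin{lem}\label{hol}
Let $P$ be a small center plaque, and let $h^s$ be the stable holonomy to a nearby smooth transversal $\Sigma$ of $W^s$. Then $P'=h^s(P)$ is a $C^1$ submanifold, and $h^s$ sends the volume of $P$ to a measure absolutely continuous with respect to the volume of $P'$.
\end{lem}

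\begin{proof}
The set $P'$ is open in the transverse intersection $\Sigma\cap W^{cs}_{loc}$. The tangent planes of $f^jP'$ lie in $E^{cs}$ and converge exponentially to $E^c$. By H\"older continuity, the Jacobians of $f^n|_P$ at $z$ and of $f^n|_{P'}$ at $h^s(z)$ have uniformly bounded ratio.

Choose a continuous function $\gamma<1$ with $\|Df|_{E^s}\|<\gamma<\|(Df|_{E^c})^{-1}\|^{-1}$, and put $\gamma_n(z)=\prod_{j<n}\gamma(f^jz)$. Let $B_n(z,a)\subset P$ be the preimage of the ball of radius $a\gamma_n(z)$ around $f^nz$ in $f^nP$. For $a\leq5$, its first $n$ iterates have diameter exponentially small in $n$, so $f^n$ has bounded distortion on it. Near $f^nz$, the holonomy from $f^nP$ to $f^nP'$ moves points by $o(\gamma_n(z))$. Hence $f^nh^s(B_n(z,1))$ contains a ball of radius $\gamma_n(z)/2$. It follows that the volume of $B_n(z,5)$ is at most $C$ times that of $h^s(B_n(z,1))$.

Let $K\subset P$ be compact and let $O\subset P'$ be an open set containing $h^s(K)$. For large $n$, the Vitali covering lemma in $f^nP$ gives disjoint sets $B_n(z_i,1)$, $z_i\in K$, whose images lie in $O$ and whose enlargements $B_n(z_i,5)$ cover $K$. So the volume of $K$ is at most $C$ times that of $O$.
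\end{proof}

\begin{thm}\label{rigid}
Let $f\in\PH$. If neither $f$ nor $f^{-1}$ is resonant, then every center foliation of $f$ is pathological.
\end{thm}

\begin{proof}
Suppose that $m(A)>0$. By Lemma \ref{twosided}, after replacing $f$ by $f^{-1}$ if necessary, we have $m(A\setminus A^+)>0$. Take $x_0$ in the support of the restriction of $m$ to this set, the coordinates $(u,t,s)$ at $x_0$, and $\eta$ from Proposition \ref{gap}. Let $m'$ be the restriction of $m$ to the part of $A\setminus A^+$ in a small foliation box around $x_0$. Project it by stable holonomy to $\Sigma=\{s=0\}$.

Since $W^s$ is absolutely continuous, the projection has a density $H(u,t)$. Each plaque $P$ projects to a graph $u=\Gamma_P(t)$ of bounded slope. By Lemma \ref{hol}, the conditional measure of $m'$ on $P$ projects to a measure $\varrho_P(t)\,dt$ on this graph. Write $y_P(t)=(\Gamma_P(t),t,0)$, and let $dP$ be the quotient measure. For almost every $t$,
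$$H(u,t)\,du=\int\varrho_P(t)\,\delta_{y_P(t)}\,dP .$$
For small $a\in\R^\ell$, define a measure on $D_t\times D_{t+a}$ by
$$\Lambda_{t,a}=\int\min\{\varrho_P(t),\varrho_P(t+a)\}\,\delta_{(y_P(t),\,y_P(t+a))}\,dP .$$
Its pairs are linked and at distance at most $C|a|$. Since $m'$ gives no mass to $A^+$, Fubini's theorem shows that for almost every $(t,a)$, almost none of these pairs is asymptotic. The marginals are at most $H(u,t)\,du$ and $H(u,t+a)\,du$. The mass missing from either marginal, integrated in $t$, is at most
$$\iint|\varrho_P(t)-\varrho_P(t+a)|\,dt\,dP .$$
This tends to zero with $a$, by continuity of translations in $L^1$ and dominated convergence.

Take a Lebesgue point of $H$ where $H>0$, and rescale $m'$ so that the value there is $1$. Given $\eta'>0$, choose a small product of balls $U\times V$ around this point with $\int_{U\times V}|H-1|<\eta'|U||V|$. Restrict $\Lambda_{t,a}$ to the pairs with both points over $U$. The mass lost over $U\times V$ lies within $C|a|$ of $\partial U\times V$, so it also tends to zero with $a$.

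Thus there are arbitrarily small $a\neq0$ and points $t\in V$ for which almost no pair is asymptotic and the marginal densities $H_1,H_2$ of the restriction satisfy $\int_U|H_i-1|\,du\leq C\eta'|U|$. Multiply the restriction by $\min\{1,1/H_1(y),1/H_2(y')\}$. The resulting measure has marginals at most $du$ and mass at least $(1-C'\eta')|U|$. For small $\eta'$ this contradicts Proposition \ref{gap}.
\end{proof}

\section{Perturbations and examples}

It remains to remove resonance by a smooth volume preserving perturbation.

\begin{thm}\label{dense}
The set of resonant maps is nowhere dense in $\PH$.
\end{thm}

We begin with a reduction. For an integer $K$, let $\cX_K$ be the set of triples $(f,x,\xi_0)$, where $f\in\cU$ and $\xi_0$ is the initial term of a chain at $x$ such that
$$|\xi|\leq K,\qquad |w_0|=1\text{ at }x,\qquad d(f^{-n}x,x)\geq1/K\ \text{ for all }n\geq1 .$$
With the topology of smooth convergence, $\cX_K$ is separable and metrizable. By \eqref{chain}, its projection to $\cU$ is proper. By Lemma \ref{nonrec}, these projections cover the resonant maps in $\cU$, which form a closed set. By the theorems of Lindel\"of and Baire, it suffices to show that every $(f_*,x_*,\xi_*)\in\cX_K$ has a closed neighborhood $\cN$ whose projection has empty interior.

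Choose new smooth coordinates $(u,y)$ centered at $x_*$, in which $m$ is a multiple of Lebesgue measure and $\R^p\times0$ is tangent to $E^u_{f_*}(x_*)$. Since $q\geq2$, a linear change of coordinates lets us arrange that, at the origin,
\begin{equation}\label{coords}
w_*=\partial_{y_2},\qquad\Pi\,\partial_{y_1}=\partial_{u_1}.
\end{equation}
From now on the data $(\ph,w,b)$ of a variation near $x_*$ refer to these coordinates.

We will choose an integer $N$, a large time $T$, a small radius $\rho$ and the neighborhood $\cN$, in this order. In particular $\rho\ll1/K$. Since $x_*$ is not periodic, we can require that a ball around $x_*$, of radius a large fixed multiple of $\rho$, is disjoint from its first $T$ images under all maps near $f_*$.

Put $O=\{|u|\leq\rho,\ |y|\leq3\rho\}$ and $y''=(y_3,\dots,y_q)$. Let $\sigma$ be the distance from $(y_1,y_2)$ to $(0,-\rho)$, and let $\partial_\theta=(y_2+\rho)\partial_{y_1}-y_1\partial_{y_2}$ generate the rotations around this point. Consider smooth functions $V(u,\sigma,y'')$ supported in the box
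$$\{|u|<\rho,\ |\sigma-\rho|<\rho/2,\ |y''|<\rho/2\}.$$
Let $h_V$ be the time-one map of $V\partial_\theta$. It preserves $m$ and the coordinate $u$, and it is supported in $O$. Moreover $h_{V+V'}=h_V\circ h_{V'}$.

Fix $f$ in the projection of $\cN$, and put $g_V=h_V\circ f$ for $V$ in a small closed $C^\infty$ neighborhood $\cV$ of $0$. Suppose that $(g_V,x,\xi_0)\in\cN$. All the $g_V$-preimages of the part of its disk over $\{|u|\leq5\rho\}$ stay away from $O$. On this part we therefore have
\begin{equation}\label{past}
(h_V^{-1})_*\xi_0=f^n_*\xi_{-n}\qquad\text{for all }n\geq1 .
\end{equation}
Let $\cK$ be the set of data $(\ph,w,b)$ of the variations $(h_V^{-1})_*\xi_0$ obtained in this way, for all $V\in\cV$. Their graphs are unstable disks of $f$, so the functions $\ph$ form a bounded set in $C^\infty$.

\begin{lem}\label{dim}
There is $d_0$, independent of $N,T,\rho$, with the following property. For small $\ep>0$, the set $\cK$ is covered by $O(\ep^{-d_0})$ sets of diameter at most $\ep$ in the norm $\|\ph\|_1+\|w\|_0+\|b\|_0$ over $\{|u|\leq2\rho\}$.
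\end{lem}

\begin{proof}
The $n$-th preimage of the disk has diameter at most $C\lambda^{-n}$, and it is a graph in one of finitely many fixed charts. By \eqref{chain}, the data of $\xi_{-n}$ there have $C^{k+2}$ norm at most $C_kL^n$. Here $k$ is a fixed integer chosen below, and $\cN$ is taken bounded in the finitely many derivatives involved.

Record the chart, a point of the preimage, and the Taylor coefficients of the data at this point up to order $k+1$. Round them to a grid of mesh $L^{-n}\lambda^{-kn}$. The number of possible records is at most exponential in $n$, with a rate depending only on $k,d,L,\lambda$. By Taylor's formula, two elements with the same record differ by at most $C_kL^n\lambda^{-kn}$ in $C^2$, on a ball of radius $C\lambda^{-n}$ containing both preimages.

By \eqref{past}, both elements are recovered by applying the same map $f^n$. One step of the graph transform and of \eqref{rec} is Lipschitz for the distance given by $\ph$ in $C^2$, $w$ in $C^1$ and $b$ in $C^0$. The dependence of $(w,b)$ on $\ph$ costs a factor $CL^n$, and it does not feed back into $\ph$. So the difference is multiplied in total by at most $CL_2^n$, where $L_2$ depends on $L$ and on a $C^4$ bound for the maps, but not on $k$. Choose $k$ with $LL_2\lambda^{-k}<1/2$, and take $n$ of order $\log(1/\ep)$.
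\end{proof}

Choose nonzero smooth functions $\psi^1,\dots,\psi^N$ with disjoint compact supports in the open unit ball of $\R^p$. Let $a_l=\partial_1\psi^l/\|\partial_1\psi^l\|_{L^2}^2$, so that $\int a_l\,\partial_1\psi^k\,du=\delta_{kl}$. We now modify the rescaled functions $\psi^k$ so that they do not see the returns to $O$.

\begin{lem}\label{test}
There are $\kappa_1<1<L_3$, independent of $N,T,\rho$, such that the following holds when $T$ is large and $\rho,\cN,\cV$ are small. Let $D$ be a graph over $\{|u|\leq5\rho\}$ that is sufficiently $C^3$ close to the disk of $\xi_*$. Let $\psi_0(u)=\rho\,\psi^k(u/\rho)$. There are smooth functions $\psi_n$, supported in $\{|u|<2\rho\}$, such that for every variation $\xi$ on $D$ with data $(w,b)$:
\begin{enumerate}
\item[(a)] $\|\psi_n\|_1\leq CL_3^n$;
\item[(b)] $|R_{g_V}(\xi,\psi_n)-R_f(\xi,\psi_n)|\leq C\kappa_1^n\|w\|_0$ for every $V\in\cV$;
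\item[(c)] if $b=0$, then $|R_f(\xi,\psi_n-\psi_0)|\leq C\kappa_1^T\rho^p(\|w\|_0+\rho\|w\|_1)$.
\end{enumerate}
The constant $C$ may depend on $N$, but not on $n,T,\rho,D$.
\end{lem}

\begin{proof}
Fix a smooth map $\iota:\R^p\to\R^p$ with $|\iota(u)|\leq|u|$ that vanishes on $\{|u|\leq2\}$ and is the identity on $\{|u|\geq3\}$. We define a smooth map $\Phi_j$ of $f^jD$ to itself. For $1\leq j\leq T$, the disk $f^jD$ misses $O$, and we let $\Phi_j$ be the identity. For $j>T$, the tangent planes of $f^jD$ are close to $E^u$, so near $x_*$ they have slope at most $1$. Consider the components of $f^jD\cap\{|u|<4\rho,\ |y|<12\rho\}$ that meet $O$ and are graphs over the whole ball $\{|u|<4\rho\}$. On each of them, let $\Phi_j$ act by $u\mapsto\rho\,\iota(u/\rho)$. Elsewhere let it be the identity. Then $\Phi_j$ moves points by at most $C\rho$, and $\|D\Phi_j\|\leq C_1$, where $C_1\geq1$ is independent of $N,T,\rho$.

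For $z\in D$, put
$$z_n=f^nz,\qquad z_{j-1}=f^{-1}\Phi_j(z_j),\qquad\psi_n(z)=\psi_0(z_0).$$
Since $f^{-1}$ contracts disks, $z_j$ is within $C\rho$ of $f^jz$ in $f^jD$. Call $j$ a {\it jump} if $\Phi_j$ is not the identity near $z_j$. At a jump, $f^jz$ is within $C\rho$ of $x_*$. By the choice of $\rho$, jumps are more than $T$ apart, and all exceed $T$. In particular $z_0$ is within $C\lambda^{-T}\rho$ of $z$. This gives the statement about supports, and we need only consider points with $|u|\leq 2\rho$. Their iterates of order greater than $T$ are far from the boundary of the iterated disk, so the components they meet are full graphs.

Suppose that $f^jz\in O$ for some $1\leq j\leq n$. There is no jump in $(j,j+T]$, so $z_j$ is within $C\lambda^{-T}\rho$ of $f^jz$. It therefore lies in the region where $\Phi_j$ is locally constant. Thus
\begin{equation}\label{avoid}
d\psi_n(z)\neq0\quad\Longrightarrow\quad f^jz\notin O\ \text{ for }1\leq j\leq n .
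\end{equation}

Put $\nu_n(z)=\prod_{j<n}\nu(f^jz)$. Take $T$ so large that $C_1^{1/T}\kappa\leq\kappa^{1/2}$. The strict inequalities \eqref{dom} persist within distance $C\rho$, so the chain rule gives
\begin{equation}\label{grad}
|d(\psi_n\circ f^{-n})|\leq C\kappa^{n/2}/\nu_n(z)
\end{equation}
at all points of $f^nD$ within $C\rho$ of $f^nz$. This implies (a). Also $\psi_n=\psi_0$ for $n\leq T$, and $\psi_n=\psi_{n-1}\circ f^{-n}\Phi_nf^n$. Hence $\Delta_n=(\psi_n-\psi_{n-1})\circ f^{-n}$ satisfies, at $f^nz$,
\begin{equation}\label{incr}
|\Delta_n|+\rho|d\Delta_n|\leq C\rho\,\kappa^{n/2}/\nu_n(z).
\end{equation}

Represent $f^n_*\xi$ by $(Y_n,b_n)$, with respect to the measure $f^n_*(du)$ and with $Y_n$ orthogonal to $f^nD$. Then $Y_{n+1}$ is the normal part of $Df(Y_n)$, and $b_{n+1}\circ f$ is $b_n$ minus the divergence of the tangent part. The disks have bounded curvature and the measures have bounded distortion. So, along the orbit of $z$,
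\begin{gather*}
|Y_{n+1}|\leq\nu|Y_n|,\qquad|\nabla Y_{n+1}|\leq\lambda^{-1}\nu|\nabla Y_n|+C|Y_n|,\\
|b_{n+1}|\leq|b_n|+C(|Y_n|+|\nabla Y_n|),
\end{gather*}
where $\nabla$ is the normal connection. Since $\nu\geq1$, we get $|Y_n|\leq C\nu_n\|w\|_0$ and $|\nabla Y_n|\leq C\nu_n\|w\|_1$. If $b=0$, we also get $|b_n|\leq Cn\nu_n\|w\|_1$ for $n\geq1$.

By \eqref{avoid}, the maps $g_V^n$ and $f^n$ agree near every $z$ with $d\psi_n(z)\neq0$. At such a point, $Df^n(\pi_{g_V}-\pi_f)Y_0=(\pi_{g_V}-\pi_f)Y_n$, which has norm at most $C\nu_n\|w\|_0$. Together with \eqref{grad}, this proves (b). Finally, by \eqref{incr},
$$|R_f(\xi,\psi_n-\psi_{n-1})|=|R_f(f^n_*\xi,\Delta_n)|\leq C\rho^p\kappa^{n/2}(\|w\|_0+n\rho\|w\|_1).$$
Summing over $n>T$ proves (c), with $\kappa_1=\kappa^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Let $\alpha$ be a H\"older exponent for $E^{cs}$ that is valid for all maps near $f_*$. Put
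$$\alpha'=\alpha\,\frac{\log(1/\kappa_1)}{\log(L_3/\kappa_1)},$$
and fix $N>d_0/\alpha'$. Cover $\cK$ by closed sets $\cK_i$ as in Lemma \ref{dim}, and choose $\xi^i\in\cK\cap\cK_i$, with data $(\ph_i,w_i,b_i)$. Let $\cV_i$ be the closed set of $V\in\cV$ for which some point of $\cN$ over $g_V$ gives an element of $\cK_i$.

Define
$$V_{i,l}=a_l(u/\rho)\,\big(\sigma-\sigma(\ph_i(u))\big)\,\chi_0(\sigma,y''),\qquad l=1,\dots,N,$$
where $\chi_0$ is a fixed cutoff equal to $1$ on a neighborhood of $(\rho,0)$ large enough for all the disks in $\cK$. These functions vanish on the graph of $\ph_i$. They lie in a bounded set of $C^\infty$ and are supported in a compact subset of the box, both independent of $i$ and $\ep$. We claim that
\begin{equation}\label{thin}
V\in\cV_i\ \text{ and }\ V'=V+\sum_lt_lV_{i,l}\in\cV_i\quad\Longrightarrow\quad|t|\leq C\ep^{\alpha'},
\end{equation}
where $C$ is independent of $i,\ep,V$.

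The maps $h_V$ and $h_{V'}$ agree on the graph of $\ph_i$. Let $D$ be the common image. On $D$ we have exactly
$$(h_{V'})_*\xi^i-(h_V)_*\xi^i=\sum_lt_l\,\xi'_l,$$
where $\xi'_l$ has data $w=a_l(u/\rho)\,d\sigma(w_i)\,\partial_\theta$ and $b=0$. Here $d\sigma(w_i)$ is evaluated on the graph of $\ph_i$, and $\partial_\theta$ on $D$.

Let $\psi_n^k$ be the functions given by Lemma \ref{test} for $D$, and put $M_{kl}=R_f(\xi'_l,\psi^k_n)$. When $\rho$ and then $\cN,\cV$ are small, both disks are within $o(\rho)$ of $\{y=0\}$. By \eqref{coords}, $d\sigma(w_i)$ is then close to $1$ and $\rho^{-1}\Pi\partial_\theta$ is close to $\partial_{u_1}$. So
$$R_f(\xi'_l,\psi_0^k)=\rho^{p+1}(\delta_{kl}+o(1)).$$
The data of $\xi'_l$ satisfy $\|w\|_0+\rho\|w\|_1\leq C\rho$, with $C$ independent of $T$ and $\rho$. By part (c) of the lemma, $M_{kl}$ differs from this value by at most $C\kappa_1^T\rho^{p+1}$. We fix $T$, and then $\rho,\cN,\cV$, so that $\rho^{-p-1}(M_{kl})$ is within $1/2$ of the identity matrix for all $n,i,V$. From now on constants may depend on these choices.

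Since $V\in\cV_i$, the data of $(h_V)_*\xi^i$ are within $C\ep$ of those of a variation that is resonant for $g_V$. Using the same test function of $u$ on both disks, and the H\"older continuity of $E^{cs}_{g_V}$, we get
$$|R_{g_V}((h_V)_*\xi^i,\psi_n^k)|\leq C\ep^\alpha\|\psi^k_n\|_1 .$$
By (a) and (b),
$$|R_f((h_V)_*\xi^i,\psi^k_n)|\leq C(\ep^\alpha L_3^n+\kappa_1^n).$$
The same bound holds for $V'$, with the same functions $\psi_n^k$. Subtracting and inverting $(M_{kl})$ gives $|t|\leq C(\ep^\alpha L_3^n+\kappa_1^n)$. Choosing $n$ to balance the two terms proves \eqref{thin}.

We now choose $V$ at random. Regard functions supported in the box as periodic on a larger cube, with real trigonometric basis $e_n$, $n\in\Z^{d-1}$. The Fourier coefficients of all the $V_{i,l}$, for all $\ep$, are bounded by positive numbers $\omega_n$ that decrease faster than every power of $|n|$. Let $\chi_1$ be a cutoff supported in the box and equal to $1$ on the supports of the $V_{i,l}$. Put
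$$V=\chi_1\sum_n(1+|n|)^d\,\omega_n\,G_n\,e_n,$$
where the $G_n$ are independent standard Gaussian variables. This function is almost surely smooth, and it lies in any given $C^\infty$ neighborhood of $0$ with positive probability.

Adding $V_{i,l}$ to $V$ amounts to translating $(G_n)$ by a square summable sequence of uniformly bounded norm. For fixed $i$ these $N$ sequences are linearly independent. Condition on the component of $(G_n)$ orthogonal to them. The remaining coordinates $t\in\R^N$ are Gaussian, with density bounded by the square root of the Gram determinant of the $N$ sequences, hence by a constant. By \eqref{thin}, $\cV_i$ has probability at most $C\ep^{N\alpha'}$.

Therefore the probability that $V\in\cV$ and $g_V$ lies in the projection of $\cN$ is at most $C\ep^{N\alpha'-d_0}$. Letting $\ep\to0$ shows that it is zero. So there are arbitrarily small $V$ for which $g_V$ is outside this projection, which therefore has empty interior.
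\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{renorm} and Theorem \ref{dense}, the maps that are not resonant form an open and dense set. These results hold for every choice of the dimensions of the bundles, and inversion is a homeomorphism. So the maps for which neither $f$ nor $f^{-1}$ is resonant also form an open and dense set. Theorem \ref{rigid} applies to all of them.
\end{proof}

Finally, if $f\in\PH$ has a $C^1$ center foliation, then every $C^1$ nearby map has a center foliation \cite[Section 7]{HPS}. This gives the following.

\begin{cor}
Let $f\in\PH$ have a $C^1$ center foliation. Then $f$ has a $C^1$ neighborhood in $\PH$ in which a $C^\infty$ open and dense set of maps have a pathological center foliation.
\end{cor}

The corollary applies to the time-one map of any smooth volume preserving Anosov flow, and to any smooth volume preserving skew product over an Anosov diffeomorphism that is partially hyperbolic with the fibers as center leaves. It also applies to any toral automorphism with a partially hyperbolic splitting. In particular, the weak unstable foliations shown in \cite{SX} to fail absolute continuity on certain open sets near a toral automorphism are pathological on an open and dense subset of a whole neighborhood of it.

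\end{document}
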